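\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}

\title{The critical curve of two-dimensional Ising percolation\\ vanishes with exponent $5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the square-lattice Ising model above the critical temperature, plus spins percolate once the external field exceeds a positive threshold $h_c(T)$. We prove that $h_c(T)=(T-T_c)^{5/2+o(1)}$ as $T\downarrow T_c$, and that the critical density of plus spins is $\frac12+(T-T_c)^{3/4+o(1)}$. No power law is assumed.
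\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega=\{-1,+1\}^{\Z^2}$ be the set of spin configurations on the square lattice. Fix a temperature $T>0$ and an external field $h\in\mathbf R$, and set the Boltzmann constant to $1$. The Ising model in a finite set $\Lambda$, with the spins outside $\Lambda$ fixed, gives $\sigma$ a probability proportional to
\[
\exp\Bigl\{\frac1T\Bigl(\sum_{\{x,y\}}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Bigr)\Bigr\},
\]
where the first sum runs over the nearest-neighbour pairs that meet $\Lambda$. For $T\ge T_c=2/\log(1+\sqrt2)$ these measures converge, as $\Lambda\uparrow\Z^2$, to a limit $\mu_{T,h}$ that does not depend on the boundary condition.

A \emph{path} moves by nearest-neighbour steps, and a \emph{$(*)$-path} may also move diagonally. Prescribing the spin along the path gives $(\pm)$-paths and $(\pm*)$-paths, and the corresponding clusters. With $\mathbf C_0^+$ the $(+)$-cluster of the origin, the critical field and the critical density are
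\[
h_c(T)=\inf\{h:\mu_{T,h}(\#\mathbf C_0^+=\infty)>0\},\qquad
p_c(T)=\mu_{T,h_c(T)}(\sigma_0=+1).
\]

Higuchi \cite{Hig93a,Hig93b} proved that $h_c(T)>0$ for $T>T_c$, that infinite $(+*)$- and $(-*)$-clusters coexist when $|h|<h_c(T)$, and that the transition is sharp (see also van den Berg \cite{vdB}). For $T\le T_c$ the threshold is zero. The graph of $h_c$ is therefore a curve of percolation transitions that ends at the Curie point. Higuchi, Takei and Zhang \cite{HTZ} extended the scaling relations of Kesten \cite{K87} to each point of this curve, with the exception of one hyperscaling relation. Their result assumes power laws for the one-arm and four-arm probabilities.

Much more has since been learned about the Curie point itself: the spin interfaces converge to $\mathrm{CLE}_3$ \cite{BH}, and their arm exponents are known \cite{Wu,KSL}. There is also recent progress on dependent models in which the two colours play the same role. This includes noise sensitivity \cite{TV} and a strategy for Cardy's formula \cite{Feng} for the Ising model on the triangular lattice, and a preprint proving Cardy's formula for Voronoi percolation \cite{OAI}. In those models symmetry fixes the threshold. On $\Z^2$ it does not, and to our knowledge no power law for the critical curve has been proved. Our main result determines how the curve reaches the Curie point.

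\begin{Theorem}\label{th:main}
As $T\downarrow T_c$,
\[ h_c(T)=(T-T_c)^{5/2+o(1)}. \]
\end{Theorem}

\begin{Corollary}\label{cor:density}
As $T\downarrow T_c$,
\[ p_c(T)-\tfrac12=(T-T_c)^{3/4+o(1)}. \]
\end{Corollary}

Near the Curie point the natural unit of the field is $(T-T_c)^{15/8}$, and Theorem \ref{th:main} shows that the threshold is smaller than this by a power. The reason is as follows. Put $\xi=(T-T_c)^{-1}$, the order of the correlation length. At $h=0$, only the use of diagonals distinguishes $(+)$-connection from $(-*)$-connection. A given diagonal matters on scale $\xi$ only if four alternating arms leave its face, which has probability about $\xi^{-21/8}$. A box of side $\xi$ therefore carries a bias $\xi^{2-21/8}=\xi^{-5/8}$ against plus. The field gives the same box a bias $h\xi^{15/8}$ in favour of plus, and the two balance at $h=\xi^{-5/2}$. The numbers $15/8$ and $-5/8$ are the magnetic and red-bond exponents of the physics literature \cite{DBN}. A field-theoretic description of the scaling region is given by Delfino \cite{Del}.

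The difficulty is that $h_c(T)$ is decided on scales far larger than $\xi$, where no exponent is known. We show that the derivatives of a large crossing probability with respect to the field and to the diagonals contain the \emph{same} unknown large-scale factor, which then cancels. We do not determine that factor. In particular, the arm power laws at fixed $T>T_c$ assumed in \cite{HTZ} are not proved here.

Several ingredients come from earlier work. Comparing two derivatives is the method of Aizenman and Grimmett \cite{AG}, and interpolation by sites at the centres of faces appears in Beffara \cite{Bef}. The variance recursion of Section \ref{s:var} adapts the two-block argument of \cite{Mar,LS}. Expanding a covariance over nested boxes is the idea behind Russo's formula in \cite[Section 8]{HTZ}. The separation and gluing of arms follows \cite{K87,GPS}; see also \cite{GMM}. What has to be added is control of all these steps, up to factors $\xi^{o(1)}$, as $T\downarrow T_c$.

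\section{Preliminaries}

Unless we say that $T=T_c$, the temperature is larger than $T_c$ and close to it. We use the scales and the range of fields
\begin{equation}\label{eq:scales}
\xi=\frac1{T-T_c},\qquad r=\frac{\xi}{(\log\xi)^2},\qquad R=\xi(\log\xi)^2,\qquad |h|\le\xi^{-9/4}.
\end{equation}
Thus $|h|R^2\le\xi^{-1/4+o(1)}$. Write $S(n)=[-n,n]^2$ and $S(x,n)=x+S(n)$; a box is identified with the set of sites in it. We omit integer parts. The constants $c,C>0$ may change from line to line, and depend only on the parameters displayed with them. The symbol $o(1)$ refers to $T\downarrow T_c$ and is uniform in all other parameters.

\subsection{Known results}

Let $\langle\cdot\rangle_T$ denote expectation under $\mu_{T,0}$. Let $\phi_T$ be the FK measure coupled to $\mu_{T,0}$ by the Edwards--Sokal construction. Let $m_T(n)$ be the mean spin at the origin in $S(n)$, with zero field and plus boundary condition. Besides the FKG and Griffiths inequalities, we use the following results.

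\begin{description}
\item[(K1)] \emph{Sharpness} (\cite{Hig93b}, \cite[Theorem 1.1]{vdB}). Let $T>T_c$. If $h<h_c(T)$, the size of the $(+)$-cluster of the origin has an exponential tail. If $h>h_c(T)$, the same holds for the $(-*)$-cluster.

\item[(K2)] \emph{The Ding--Song--Sun inequality} \cite{DSS}. Consider a ferromagnetic Ising model on a finite graph with arbitrary site-dependent fields. Then $\Cov(\sigma_x,\sigma_y)$ is at most its value at zero field. The difference between the means of $\sigma_x$ under plus and minus boundary conditions is also at most its value at zero field.

\item[(K3)] \emph{The exact solution.} For $x\ne0$ we have $\langle\sigma_0\sigma_x\rangle_T\le\min\{C|x|^{-1/4},e^{-c|x|/\xi}\}$ \cite{MW}. On the $n\times n$ torus at zero field, the variance of $\sum_{\{x,y\}}\sigma_x\sigma_y$ is at most $Cn^2\log n$ for $|T-T_c|\le1/n$ \cite{FF}.

\item[(K4)] \emph{Critical FK estimates} \cite{DHN}. At $T_c$, a rectangle of bounded aspect ratio has an open crossing with probability at least $c$, and likewise a dual-open crossing. This holds uniformly in boundary conditions imposed at a distance comparable to its size. Moreover $\phi_{T_c}(0\leftrightarrow\partial S(n))\ge cn^{-1/8}$ and $m_{T_c}(n)\le Cn^{-1/8}$.

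\item[(K5)] \emph{The general RSW theorem} \cite{KT}. Let $A(n,m)$ be the event that $[-n,n]\times[-m,m]$ is crossed horizontally. For each $k\ge1$ there is an increasing homeomorphism $\psi_k$ of $[0,1]$ such that $P(A(kn,n))\ge\psi_k(P(A(n,kn)))$ for every positively associated bond percolation $P$ on $\Z^2$ that is invariant under the lattice symmetries.

\item[(K6)] \emph{Simple loops} \cite[Theorem 1]{BH}. Consider the critical model in a square with plus boundary condition, and let the mesh tend to zero. The leftmost interface loops converge to $\mathrm{CLE}_3$. With probability tending to one, every macroscopic interface loop, whichever way it turns at checkerboard faces, is close as a curve to a leftmost loop. The loops of $\mathrm{CLE}_3$ are simple, and finitely many of them exceed any given diameter.

\item[(K7)] \emph{The four-arm exponent} (\cite{Wu}; \cite[Theorem 1.1]{KSL} with $q=2$). Let $\cA^{\rm nn}(m,n)$ be the event that four disjoint monochromatic paths of alternating signs cross the annulus between $\partial S(m)$ and $\partial S(n)$. For $\varepsilon>0$, if $m$ and $n/m$ are large enough, then
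\[ (m/n)^{21/8+\varepsilon}\le\mu_{T_c,0}(\cA^{\rm nn}(m,n))\le(m/n)^{21/8-\varepsilon}. \]
\end{description}

A plus boundary condition is a bounded field on the boundary vertices. Switching it on gradually and using (K2) and (K3) bounds $m_T(n)$ by $Cne^{-cn/\xi}$. With (K4) and monotonicity in $T$, this gives
\begin{equation}\label{eq:m}
m_T(n)\le C\min\{n^{-1/8},\,ne^{-cn/\xi}\}.
\end{equation}

\subsection{Mixing property}

\begin{Lemma}\label{lem:mix}
Consider the Ising model at $T\ge T_c$ on a finite rectangle $\Lambda$, with arbitrary site-dependent fields, and hence with any boundary condition. Let $I,J\subset\Lambda$ satisfy one of the following.
\begin{enumerate}
\item[(a)] $I\subset S(x,n)$ and $J\cap S(x,3n/2)=\emptyset$.
\item[(b)] The height of $\Lambda$ is at most twice its width, $I$ lies in its left third, and $J$ lies in its right third.
\end{enumerate}
Then the joint law of $(\sigma_I,\sigma_J)$ lies between $c$ and $C$ times the product of its marginals.
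\end{Lemma}

\begin{proof}
Let $\ell(\eta,\zeta)$ be the logarithm of the probability that $(\sigma_I,\sigma_J)=(\eta,\zeta)$. The FKG lattice condition passes to marginals, so $\ell$ is supermodular. Hence
\[ u(\eta,\zeta):=\ell(\eta,\zeta)-\ell(\eta,-)-\ell(-,\zeta)+\ell(-,-) \]
satisfies $0\le u\le u(+,+)=:4K$. The joint law is a product function times $e^u$, so it suffices to bound $K$.

Contract $I$ and $J$ to single vertices $i$ and $j$. The law of $(\sigma_i,\sigma_j)$ in the contracted model is proportional to $\exp(K\sigma_i\sigma_j+b\sigma_i+b'\sigma_j)$ for some $b,b'$. Add fields at $i$ and $j$ that cancel $b$ and $b'$. The covariance becomes $\tanh K$. By (K2) it is at most the zero-field correlation. That correlation is the FK probability that $I$ is connected to $J$, when each is wired and the rest of the boundary is free. By monotonicity in the temperature and in the boundary condition, and by (K4), this probability is at most $1-c$.
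\end{proof}

A field satisfying (\ref{eq:scales}) changes probabilities in $S(x,10R)$, given the outside, by a factor $1+O(|h|R^2)$. Therefore, for $n\le5R$ and an event $E$ determined by the spins in $S(x,n)$,
\begin{equation}\label{eq:mix}
c\,\mu_{T,0}(E)\le\mu_{T,h}\bigl(E\bigm|\text{spins outside }S(x,3n/2)\bigr)\le C\mu_{T,0}(E).
\end{equation}
The same holds for nonnegative functions of these spins, and also at $T=T_c$, $h=0$, for all $n$.

\subsection{Gibbs measures with periodic boundary condition}

We use the torus to show that below the scale $r$ the model is comparable to the critical one.

\begin{Lemma}\label{lem:transfer}
Let $P_T$ be the Edwards--Sokal coupling at zero field, and let $E$ depend on the spins and edges in $S(2r)$. Then
\[ P_T(E)\le CP_{T_c}(E)+\xi^{-10},\qquad P_{T_c}(E)\le CP_T(E)+\xi^{-10}. \]
\end{Lemma}

\begin{proof}
The conditional probability of $E$ given the spins is a function of the spins in $S(2r)$. By Lemma \ref{lem:mix} we may therefore work on the torus of side $n=8r$, provided the additive error there is $o(\xi^{-10})$. The law of the spins given the edges does not depend on $T$, so it is enough to compare the FK measures.

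With $e^u=e^{2/T}-1$, the FK weight is $e^{u|\omega|}2^{k(\omega)}$, where $|\omega|$ counts open edges and $k(\omega)$ counts clusters. The logarithm $\Psi(u)$ of the partition function is that of the Ising model plus $2n^2/T$. By (K3), $\Psi''\le Cn^2\log n$ for $|T-T_c|\le1/n$.

Let $\phi,\phi'$ be the two FK measures, in either order, with parameters $u$ and $u+\delta$. Then $|\delta|\le C/\xi$. Put $X=\log(d\phi'/d\phi)$ and $\lambda=(\log\xi)^{3/2}$. Since $\lambda\delta n\to0$,
\[
\log\phi(e^{\lambda X})=\Psi(u+\lambda\delta)-\Psi(u)-\lambda\bigl(\Psi(u+\delta)-\Psi(u)\bigr)\le C\lambda^2\delta^2n^2\log n\le C.
\]
Thus $\phi'(X>1)\le e^{1-\lambda}\phi(e^{\lambda X})\le Ce^{-\lambda}=o(\xi^{-10})$. On $\{X\le1\}$ we have $\phi'\le e\,\phi$.
\end{proof}

Let $G_x$ be the FK event that $S(x,2r)\setminus S(x,r)$ contains an open circuit around $S(x,r)$ which is joined to $x$ by an open path in $S(x,2r)$. By (K4), the FKG inequality and Lemma \ref{lem:transfer},
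\begin{equation}\label{eq:G}
\phi_T(G_x)\ge cr^{-1/8}.
\end{equation}

\subsection{Random diagonals}

Add a site $z_x=x+(\frac12,\frac12)$ at the centre of every face and join it to the four corners. This gives a triangulation $\G$. We call the new sites \emph{faces}. Give them signs $\tau_z$, independent of each other and of $\sigma$, with $\tau_z=+$ with probability $s_z\in[0,1]$. Let $\PP$ be the joint law of $\sigma\sim\mu_{T,h}$ and $\tau$. We write $\PP_{h,s}$ when all $s_z$ equal $s$; otherwise the $s_z$ are arbitrary.

When $s=0$, plus connection in $\G$ is $(+)$-connection and minus connection is $(-*)$-connection. When $s=1$ the roles are exchanged. An \emph{interface} is a path in the dual of $\G$ that separates plus from minus sites. Since the faces are independent, the FKG inequality and Lemma \ref{lem:mix} remain valid when they are included.

\section{Power law estimates for four-arm paths}

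Let $\cA_x(m,n)$ be the event that, \emph{for some choice of} $\tau$, four disjoint monochromatic paths of $\G$ with alternating signs cross the annulus between $\partial S(x,m)$ and $\partial S(x,n)$. It depends only on $\sigma$.

Let $\cI_x(n)$ be the event that the corners of the face $z_x$ have alternating signs and that each is joined to $\partial S(x,n)$ by a monochromatic path of $\G\setminus\{z_x\}$. Call $z_x$ an \emph{$n$-pinch} if $\cI_x(n)$ holds for some choice of $\tau$. This implies $\cA_x(2,n)$.

\begin{Proposition}\label{prop:arms}
For every $\varepsilon\in(0,1/8]$ and $2\le m\le n\le r$,
\begin{align}
\PP(\cA_x(m,n))&\le C_\varepsilon(m/n)^{21/8-\varepsilon},\label{eq:armup}\\
\PP(\cI_x(n))&\ge c_\varepsilon n^{-21/8-\varepsilon}.\label{eq:armlow}
\end{align}
\end{Proposition}

\begin{proof}
By (\ref{eq:mix}) and Lemma \ref{lem:transfer}, it suffices to work at $T=T_c$ and $h=0$, provided that we prove (\ref{eq:armlow}) with nearest-neighbour arms. Take $x=0$.

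$1^\circ)$ For fixed $\delta\in(0,1)$, the probability that $S(n)$ contains a $\delta n$-pinch tends to zero. To see this, use (\ref{eq:mix}) to pass to $S(4n)$ with plus boundary condition, where all interfaces are loops. Four interface strands leave a pinch $z$. For one of the two values of $\tau_z$ they belong to a single loop. This loop visits $z$ twice, and both arcs between the visits have diameter at least $\delta n/2$. By (K6), such a loop exists with probability tending to zero.

$2^\circ)$ Fix a large $K$. Suppose that $\cA_0(m,Km)$ occurs and that $S(Km)$ contains no $m/2$-pinch. We claim that $\cA^{\rm nn}(3m,Km/3)$ occurs. Put $M=S(Km/2)\setminus S(2m)$.

The two minus arms cut the annulus into two sectors, each crossed by a plus arm. Turn to minus, one at a time, the faces of $M$ inside these sectors. Suppose that turning $z$ destroyed the last plus crossing of a sector. Then two corners of $z$ would have plus paths to the two boundaries of the annulus. The other two corners would have minus paths to the two minus arms, and hence to the outer boundary. So $z$ would be an $m/2$-pinch, which is excluded.

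We thus obtain two plus arms that use no face of $M$. Keep them fixed and repeat the procedure with the signs exchanged. The four resulting arms use no face of $M$, which proves the claim.

$3^\circ)$ By $1^\circ)$, $2^\circ)$ and (K7), for $K$ large and then $m$ large,
\[ \mu_{T_c,0}(\cA_0(m,Km))\le2(9/K)^{21/8-\varepsilon/2}. \]
Apply this in the annuli with inner radii $m(2K)^j$, $j\ge0$. By (\ref{eq:mix}), the probability that all of them are crossed is at most the product of their probabilities times a factor $C$ per annulus. Taking $K$ large gives (\ref{eq:armup}); small values of $m$ only affect $C_\varepsilon$.

$4^\circ)$ Fix $m$ large enough for (K7), and let $D=\{y:|y^1|+|y^2|\le2m+20\}$. On $\cA^{\rm nn}(m,n)$, keep each arm from its last visit to $D$. The four points of last visit can be joined to the corners of $z_0$ by disjoint paths in $D$. Indeed, by Hall's theorem they can be moved disjointly through ten successive layers of $D$. Deleting three vertices leaves one of these four paths intact and does not disconnect the vertices at depth ten or more, so Menger's theorem applies. Repainting the joining paths costs a factor depending only on $m$, and it preserves the cyclic order of the signs. With (K7), this proves (\ref{eq:armlow}).
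\end{proof}

Since $21/8>2$, diagonals remain unimportant somewhat beyond the correlation length. This gives circuits of both signs up to the scale $R$.

\begin{Lemma}\label{lem:circuit}
Let $2\le n\le R$. Conditionally on everything outside $S(x,3n)$, the annulus $S(x,2n)\setminus S(x,n)$ contains a $(+)$-circuit around $S(x,n)$ with probability at least $c$. The same holds for $(-)$-circuits.
\end{Lemma}

\begin{proof}
By (\ref{eq:mix}) and symmetry, it suffices to treat $(+)$-circuits under $\mu_{T,0}$. Bounded $n$ is covered by finite energy. By duality and symmetry, $S(n)$ has a horizontal $(+*)$-crossing with probability at least $1/2$. On this event, set $\tau=+$ in $S(n)$ and $\tau=-$ elsewhere. Then $[-n,n]\times[-2n,2n]$ has a horizontal plus crossing in $\G$.

Now turn to minus, one at a time, the faces $z\in S(n)$ with $|z^1|\le n/2$. The crossing survives unless one of them is an $n/3$-pinch. By (\ref{eq:armup}) this has probability at most $Cn^2\min\{n,r\}^{-5/2}$, which is less than $1/4$ for large $n\le R$. Hence $[-n/3,n/3]\times[-2n,2n]$ has a horizontal $(+)$-crossing with probability at least $1/4$.

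Apply (K5), declaring an edge open when both its endpoints are plus. Then $[-2n,2n]\times[-n/3,n/3]$ is crossed horizontally with probability at least $c$. Four such crossings give a circuit, by the FKG inequality.
\end{proof}

\section{Variance argument}\label{s:var}

From now on $N\ge100R$ is an integer, and
\[ Q=Q_{a,b}=[-a,a]\times[-b,b],\qquad a,b\in\{N+1,\dots,2N\}. \]
Let $f=f_{a,b}$ be the indicator that $Q$ has a horizontal plus crossing in $\G$. Then $1-f$ is the indicator of a vertical minus crossing. All estimates are uniform in $N$.

For a set $B$ of sites of $\G$, let $f^{B+}$ and $f^{B-}$ be the values of $f$ after all sites of $B$ are set to plus or to minus. Call $B$ \emph{pivotal} if $f^{B+}\ne f^{B-}$. This event depends only on the sites outside $B$. Write $\EE_B$ and $\Var_B$ for the mean and variance given everything outside $B$, and put
\begin{align*}
p_x(n)&=\PP(S(x,n)\text{ is pivotal}),&\Pi(n)&=\sum_{x\in\Z^2}p_x(n),\\
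v_x(n)&=\EE[\Var_{S(x,n)}f],&V(n)&=\sum_{x\in\Z^2}v_x(n).
\end{align*}
These quantities increase with $n$, and $v_x(n)\le p_x(n)$. The unknown large-scale factor mentioned in the introduction is $V(r)$.

\begin{Lemma}[cf. \cite{LS}]\label{lem:growth}
For $2\le m\le n$ we have $V(n)\le C(n/m)^CV(m)$.
\end{Lemma}

\begin{proof}
Let $B$ be a rectangle as in Lemma \ref{lem:mix}(b). Let $B_1,B_2$ be subrectangles of full height that contain its left and its right two thirds. Condition on the outside of $B$, and put $f_i=\EE_{B_i}f$. Then $f_1$ is a function of the right third of $B$, and $f_2$ is a function of the left third.

By Lemma \ref{lem:mix}, $\EE_B(f_1-f_2)^2$ is at least $c$ times the value it would have if $f_1$ and $f_2$ were independent. Hence it is at least $c\Var_Bf_1$. It follows that
\begin{align*}
\Var_Bf&=\EE_B(f-f_1)^2+\Var_Bf_1\\
&\le C\,\EE_B\bigl[(f-f_1)^2+(f-f_2)^2\bigr]=C\,\EE_B\bigl[\Var_{B_1}f+\Var_{B_2}f\bigr].
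\end{align*}
Apply this to $S(x,n)$ horizontally, and then to each of the two pieces vertically. With $n'=\lceil2n/3\rceil$, we find that $v_x(n)$ is at most $C$ times the sum of $v_y(n')$ over the four points $y=x+(\pm(n-n'),\pm(n-n'))$. Summing over $x$ gives $V(n)\le CV(n')$. Since $n'\le4n/5$ for $n\ge3$, iteration proves the lemma.
\end{proof}

\begin{Lemma}\label{lem:screen}
Let $2\le n\le R$ and $B=S(x,n)$.
\begin{enumerate}
\item[(i)] If $S(x,2n)\setminus B$ contains a $(\pm)$-circuit around $B$, then $f=f^{B\pm}$.
\item[(ii)] $\Pi(n)\le CV(3n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Take a $(+)$-circuit $\gamma$, and suppose that a crossing passes through $B$ once $B$ is set to plus. Some component $\gamma'$ of $\gamma\cap Q$ separates $B\cap Q$ from $Q\setminus S(x,2n)$ in $Q$. Replace the part of the crossing between its first and last visits to $\gamma'$ by an arc of $\gamma'$. If an end of the crossing lies on the same side of $\gamma'$ as $B$, then $\gamma'$ meets the corresponding side of $Q$, and we end the crossing there. The new crossing avoids $B$. For a $(-)$-circuit, argue in the same way with $1-f$.

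(ii) Condition on the outside of $S(x,3n)$. By (i), the FKG inequality and Lemma \ref{lem:circuit},
\[ \PP(f=1)\ge c\,\PP(f^{B+}=1),\qquad\PP(f=0)\ge c\,\PP(f^{B-}=0). \]
Both right-hand sides are at least $c\,\PP(B\text{ is pivotal})$. The variance of $f$ is at least half the smaller of the two left-hand sides. Averaging gives $p_x(n)\le Cv_x(3n)$.
\end{proof}

Since $R/r=(\log\xi)^4$, the two lemmas give
\begin{equation}\label{eq:window}
V(r)\le\Pi(r)\le\Pi(R)\le(\log\xi)^CV(r).
\end{equation}

Boxes on the boundary of $Q$ are handled by averaging over the rectangle. Let $W=W_{a,b}$ be the sum of $v_x(r)$ over those $x$ for which $S(x,r)$ meets $\partial Q$.

\begin{Lemma}\label{lem:boundary}
Under $\PP_{h,s}$, the average of $W_{a,b}$ over $a,b\in\{N+1,\dots,2N\}$ is at most $Cr^2$.
\end{Lemma}

\begin{proof}
Put $B=S(x,r)$. For both $i=0$ and $i=1$ we have $v_x(r)\le\PP(B\text{ is pivotal},\,f=i)$. If $B$ meets a vertical side of $Q$, it is disjoint from $Q_{a-3r,b}$. Taking $i=0$ then gives $v_x(r)\le\EE f_{a-3r,b}-\EE f_{a,b}$. If $B$ meets a horizontal side, taking $i=1$ gives $v_x(r)\le\EE f_{a,b}-\EE f_{a,b-3r}$. These differences telescope, so their averages are at most $3r/N$. There are at most $CrN$ relevant points $x$.
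\end{proof}

\section{Russo's formula for the external field}

By (K2) and (K3), covariances decay exponentially, uniformly in the field and in the volume. We may therefore differentiate in infinite volume:
\begin{equation}\label{eq:dh}
\frac{\partial}{\partial h}\EE f=\frac1T\sum_{x\in\Z^2}\Cov(\sigma_x,f).
\end{equation}
Every term is nonnegative, by the FKG inequality.

\begin{Proposition}\label{prop:h}
For arbitrary face probabilities $(s_z)$,
\[ \frac{\partial}{\partial h}\EE f=\xi^{-1/8+o(1)}\,V(r). \]
\end{Proposition}

\begin{proof}
$1^\circ)$ \emph{Upper bound.} Let $M_x$ be the sum of the spins in $S(x,r)$. For $k\ge1$, let $\cG_k$ be generated by the sites outside $S(x,2^kr)$. Conditioning successively,
\begin{equation}\label{eq:expand}
\Cov(M_x,f)=\EE\Cov(M_x,f\mid\cG_1)+\sum_{k\ge1}\EE\Cov\bigl(\EE[M_x\mid\cG_k],f\bigm|\cG_{k+1}\bigr).
\end{equation}
By (K2) and (K3), $\Var(M_x\mid\cG_1)\le Cr^{15/4}$. Also, $f$ is constant given $\cG_1$ unless $S(x,2r)$ is pivotal. So the first term of (\ref{eq:expand}) is at most $Cr^{15/8}p_x(2r)$.

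By (K2), the oscillation of $\EE[M_x\mid\cG_k]$ is at most $Cr^2m_T(2^{k-1}r)$. Since $f$ takes only the values $0$ and $1$, we have $|\Cov(g,f)|\le(\sup g-\inf g)\Var f$ for any $g$. So the $k$th term of the sum is at most $Cr^2m_T(2^{k-1}r)\,v_x(2^{k+1}r)$.

Sum over $x$, divide by the number of vertices in $S(r)$, and use Lemma \ref{lem:growth}:
\[
\sum_x\Cov(\sigma_x,f)\le Cr^{-1/8}\Pi(2r)+CV(r)\sum_{k\ge1}C^km_T(2^{k-1}r).
\]
By (\ref{eq:m}), the terms with $2^kr\le R$ add up to at most $(\log\xi)^Cr^{-1/8}$. The remaining terms add up to less than any power of $1/\xi$. The upper bound now follows from (\ref{eq:window}).

$2^\circ)$ \emph{Lower bound.} Fix $x$, and put $B=S(x,r)$ and $B'=S(x,R)$. Let $\nu$ be the conditional law in $B'$ given the outside. Let $\nu_0$ be the law with the same boundary condition and zero field. The $\nu$-means of $\sigma_x$ and of $f$ increase with the outside configuration. So the FKG inequality gives
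\begin{equation}\label{eq:local}
\Cov(\sigma_x,f)\ge\EE[\Cov_\nu(\sigma_x,f)].
\end{equation}
The density of $\nu$ with respect to $\nu_0$ is $1+O(|h|R^2)$. Both covariances vanish unless $B'$ is pivotal. Hence
\begin{equation}\label{eq:nofield}
\Cov_\nu(\sigma_x,f)\ge\Cov_{\nu_0}(\sigma_x,f)-C|h|R^2\,1_{\{B'\text{ pivotal}\}}.
\end{equation}

Extend $\nu_0$ by the Edwards--Sokal edges, and split $\sigma_x=\sigma_x1_{G_x}+\sigma_x1_{G_x^c}$. For the first part, put
\[ g^\pm(\sigma)=\nu_0(G_x,\ \sigma_x=\pm1\mid\sigma). \]
Given $\sigma$, the edges between equal spins are open independently with a fixed probability. So $g^+$ is increasing, $g^-$ is decreasing, and both depend only on the spins in $S(x,2r)$. By (\ref{eq:mix}) and (\ref{eq:G}), $\nu_0(g^\pm)\ge cr^{-1/8}$.

When $g^\pm>0$ there is a $(\pm)$-circuit around $B$. So $fg^\pm=f^{B\pm}g^\pm$ by Lemma \ref{lem:screen}(i). The FKG inequality now gives
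\begin{align}
\Cov_{\nu_0}(\sigma_x1_{G_x},f)&=\Cov_{\nu_0}(g^+-g^-,f)\notag\\
&\ge\nu_0(g^+)\,\nu_0(f^{B+}-f)+\nu_0(g^-)\,\nu_0(f-f^{B-})\label{eq:main}\\
&\ge cr^{-1/8}\,\nu(B\text{ is pivotal}).\notag
\end{align}

For the second part, let $F$ be the event that the FK cluster of $x$ reaches the boundary of $B'$. The edge marginal of $\nu_0$ is the wired measure conditioned on a decreasing event, so $\nu_0(F)\le m_T(R)$. Off $F$, the cluster of $x$ receives an independent fair sign, and $f$ increases with this sign. Therefore $\sigma_x1_{G_x^c\setminus F}$ has mean zero and nonnegative covariance with $f$. Consequently
\begin{equation}\label{eq:rest}
\Cov_{\nu_0}(\sigma_x1_{G_x^c},f)\ge-m_T(R)\,1_{\{B'\text{ pivotal}\}}.
\end{equation}

Combining (\ref{eq:local})--(\ref{eq:rest}) and summing over $x$, we obtain
\[
\sum_x\Cov(\sigma_x,f)\ge cr^{-1/8}\Pi(r)-\bigl(C|h|R^2+m_T(R)\bigr)\Pi(R).
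\]
The last bracket is at most $\xi^{-1/4+o(1)}$, by (\ref{eq:scales}) and (\ref{eq:m}). By (\ref{eq:window}), the right-hand side is at least $\xi^{-1/8-o(1)}V(r)$.
\end{proof}

\section{Russo's formula for the diagonals}

The faces are independent, so the classical formula of Russo applies to them:
\begin{equation}\label{eq:ds}
\frac{\partial}{\partial s_z}\EE f=\PP(z\text{ is pivotal}).
\end{equation}
Call $x$, and also $z_x$, \emph{interior} if $S(x,r)\subset Q\setminus\partial Q$.

\subsection{Upper bound}

\begin{Proposition}\label{prop:sup}
For arbitrary face probabilities $(s_z)$,
\[ \sum_{z\text{ interior}}\PP(z\text{ is pivotal})\le\xi^{-21/8+o(1)}\,V(r). \]
\end{Proposition}

\begin{proof}
If an interior face $z_x$ is pivotal, then $\cA_x(2,r)$ occurs and $S(x,2r)$ is pivotal. The second event depends only on the outside of $S(x,2r)$. By (\ref{eq:mix}) and (\ref{eq:armup}), the probability of both is at most $\xi^{-21/8+o(1)}p_x(2r)$. Sum over $x$ and use (\ref{eq:window}).
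\end{proof}

\subsection{Extension argument}

In the rest of this section the measure is $\PP_{h,s}$. Fix an interior $x$, a small $\eta>0$, and a scale $\rho\le r/64$ with $\eta\rho$ large. We join four arms leaving $z_x$ to four arms arriving from the sides of $Q$.

If the corners of $z_x$ have alternating signs, an interface leaves this face through each of its four edges. Let $E^{\rm in}$ be the event that all four reach $\partial S(x,4\rho)$ before returning to the face, and that their first hitting points, called \emph{tips}, are at least $\eta\rho$ apart.

Give $Q$ an extra layer of plus sites along its vertical sides and of minus sites along its horizontal sides. An interface then starts at each corner of $Q$, and the way the corners are paired determines $f$. Let $E^{\rm out}$ be the event that these four interfaces reach $\partial S(x,16\rho)$, at tips that are at least $\eta\rho$ apart.

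Put $\pi(n)=\PP_{h,s}(\cI_0(n))$.

\begin{Lemma}\label{lem:sep}
With $C$ independent of $\eta$,
\[
\PP(E^{\rm in})\ge\pi(8\rho)-C\eta\,\pi(\rho),\qquad
\PP(E^{\rm out})\ge p_x(8\rho)-C\eta\,p_x(32\rho).
\]
\end{Lemma}

\begin{proof}
On $\cI_x(8\rho)$, each of the four inner interfaces is confined between two arms, and so continues to $\partial S(x,8\rho)$. Suppose that two of the tips on $\partial S(x,4\rho)$ are within distance $\eta\rho$. The parts of the two interfaces before and after their tips are four disjoint strands that travel a distance at least $\rho$ from there. Hence $\cA_y(3\eta\rho,\rho/2)$ occurs for one of $C/\eta$ prescribed points $y\in\partial S(x,4\rho)$.

By (\ref{eq:armup}), the union of these events has probability at most $C\eta^{-1}\eta^2=C\eta$. It depends only on the outside of $S(x,3\rho)$, whereas $\cI_x(\rho)\supset\cI_x(8\rho)$ depends only on $S(x,\rho)$. Lemma \ref{lem:mix} gives the first inequality.

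If $S(x,8\rho)$ is pivotal, then all four outer interfaces come within distance $1$ of it. Otherwise one of them, and with it the pairing of the corners, would be unaffected by the sites in that box. As before, two close tips on $\partial S(x,16\rho)$ force an event of probability at most $C\eta$, which now depends only on $S(x,17\rho)$. The box $S(x,32\rho)$ is also pivotal, and this depends only on its outside. Lemma \ref{lem:mix} gives the second inequality.
\end{proof}

\begin{Lemma}\label{lem:glue}
$\PP(z_x\text{ is pivotal})\ge c(\eta)\,\PP(E^{\rm in})\,\PP(E^{\rm out})$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:mix}, $\PP(E^{\rm in}\cap E^{\rm out})\ge c\,\PP(E^{\rm in})\PP(E^{\rm out})$. On this event, reveal the endpoints of the edges of $\G$ crossed by the eight interfaces up to their tips. The remaining spins form an Ising model with the revealed spins as boundary condition. No revealed site lies in the open annulus $H$ between $\partial S(x,4\rho)$ and $\partial S(x,16\rho)$.

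$1^\circ)$ The outer interfaces cut the part of $Q$ outside the larger square into four sectors, one for each side of $Q$. Each sector meets $\partial H$ in an arc between consecutive tips. Every revealed site of a sector, including its arc, has the sign of the corresponding side of $Q$ and is joined to that side by a path of this sign.

In the same way, the inner interfaces define four sectors of the smaller square, one for each corner of $z_x$. In both families the signs alternate. Number the sectors cyclically, so that the inner and outer sectors with index $i$ have the same sign.

$2^\circ)$ For each $i$ draw a simple polygonal line as follows. Its \emph{central piece} runs in $H$ from the inner arc $i$ to the outer arc $i$. At each end the line passes through the arc $i$ and turns around the tip between the sectors $i$ and $i+1$, staying within $\eta\rho/4$ of that tip. It then returns through the arc $i+1$ and finishes with a short \emph{end piece} in $H$.

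The tips are $\eta\rho$ apart. So the lines can be chosen with length at most $C(\eta)\rho$, and such that their $c(\eta)\rho$-neighbourhoods are disjoint simple corridors. Let $K_i$ be the set of vertices of $\Z^2$ in the $i$th corridor. Let $U_i$ be the connected component of the unrevealed vertices of $K_i$ that contains the central piece.

Outside $H$, a path can pass from one sector to another only along an edge crossed by an interface, and both endpoints of such an edge are revealed. Therefore $U_i$ does not reach the end pieces. Moreover, every vertex of $K_i\setminus U_i$ adjacent to $U_i$ is a revealed vertex of the inner or the outer sector $i$.

$3^\circ)$ Suppose that the sectors with index $i$ are plus; the other case is symmetric. Let $D_i$ be the event that a $(+)$-path in $U_i$ joins revealed vertices of these two sectors. Condition on everything outside $U_i$. By $2^\circ)$, the boundary spins of $U_i$ that lie in $K_i$ are all plus. So the conditional law dominates the restriction to $U_i$ of the Ising model in $K_i$ with minus boundary condition.

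In the latter model, a $(+)$-path joins the two end pieces with probability at least $c(\eta)$. Indeed, cover the line by $C(\eta)$ boxes $S(y,n)$ with $S(y,3n)\subset K_i$, whose consecutive centres are at $\ell^\infty$-distance $3n/2$. Circuits in consecutive annuli $S(y,2n)\setminus S(y,n)$ must intersect. Lemma \ref{lem:circuit} and the FKG inequality give the bound.

Such a path contains a subpath that realizes $D_i$. So $D_i$ has conditional probability at least $c(\eta)$, whatever happens outside $U_i$. The sets $U_i$ are disjoint, so all four events $D_i$ occur with probability at least $c(\eta)^4$. In that case two opposite corners of $z_x$ have plus paths to the vertical sides of $Q$, and the other two have minus paths to the horizontal sides. Thus $z_x$ is pivotal.
\end{proof}

\subsection{Lower bound}

\begin{Proposition}\label{prop:slow}
Under $\PP_{h,s}$, uniformly in $s\in[0,1]$,
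\[ \frac{\partial}{\partial s}\EE f\ge\xi^{-21/8-o(1)}\,V(r)-\xi^{-5/2}\,W. \]
\end{Proposition}

\begin{proof}
Fix $\delta\in(0,1/30)$. We first find a scale $\rho$, which may depend on $T,h,s$, such that
\begin{equation}\label{eq:double}
\xi^{1-\delta}\le\rho\le r/64,\qquad\pi(\rho)\le8^3\,\pi(8\rho).
\end{equation}
Suppose that no scale $r8^{-k}$ in this range has the second property. Multiplying the reverse inequalities gives $\pi(\xi^{1-\delta})\ge\xi^{3\delta-o(1)}\pi(r/8)$. By Proposition \ref{prop:arms}, this forces $21\delta/8\ge3\delta-o(1)$, which is false for $T$ close to $T_c$.

Choose $\eta$ small, independently of $T$ and $\delta$. By (\ref{eq:double}) and Lemma \ref{lem:sep}, $\PP(E^{\rm in})\ge\pi(8\rho)/2$. Lemmas \ref{lem:sep} and \ref{lem:glue} then show that, for interior $x$,
\[ \PP(z_x\text{ is pivotal})\ge c(\eta)\,\pi(8\rho)\bigl(p_x(8\rho)-C\eta\,p_x(32\rho)\bigr), \]
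where we may assume $c(\eta)\le1$.

The sum of $p_x(8\rho)$ over interior $x$ is at least $V(8\rho)-W$. By Lemmas \ref{lem:growth} and \ref{lem:screen}, $\Pi(32\rho)\le CV(8\rho)$. So for small $\eta$, (\ref{eq:ds}) gives
\[ \frac{\partial}{\partial s}\EE f\ge c(\eta)\,\pi(8\rho)\Bigl(\tfrac12V(8\rho)-W\Bigr). \]
By Proposition \ref{prop:arms} and the choice of $\delta$,
\[ \xi^{-21/8-o(1)}\le\pi(8\rho)\le\xi^{-5/2}. \]
By Lemma \ref{lem:growth}, $V(8\rho)\ge c\,\xi^{-C\delta}V(r)$. Since $\delta$ is arbitrarily small, the proposition follows.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{th:main}}

Fix $\varepsilon\in(0,1/4)$, and fix $T$ close enough to $T_c$ in terms of $\varepsilon$. For a given $h_0>0$ we move along the segment
\[ h(u)=(1-2u)h_0,\qquad s=u,\qquad0\le u\le1. \]
Its two endpoints are exchanged by flipping all signs. The limit $N\to\infty$ is taken with $T$ fixed. In both steps below, the fields on the segment satisfy (\ref{eq:scales}).

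$1^\circ)$ \emph{Upper bound.} Let $h_0=\xi^{-5/2+\varepsilon}$, and suppose that $h_0<h_c(T)$. Take $Q=S(2N)$. We keep the faces near $\partial Q$ frozen:
\begin{itemize}
\item $s_z=1$ within distance $2r$ of the vertical sides;
\item $s_z=0$ for the other faces within distance $2r$ of the horizontal sides;
\item $s_z=u$ for the remaining faces of $Q$, which are all interior.
\end{itemize}
Let $\Phi_N(u)$ be the mean of $f$ with these probabilities and the field $h(u)$. By Propositions \ref{prop:h} and \ref{prop:sup},
\begin{equation}\label{eq:decr}
\Phi_N'(u)\le\bigl(\xi^{-21/8+o(1)}-2h_0\,\xi^{-1/8-o(1)}\bigr)V(r)\le0.
\end{equation}

At $u=0$, all faces in the middle vertical strip of $Q$ are minus. A plus crossing therefore contains a $(+)$-path of diameter at least $N$. Since $h_0<h_c(T)$, (K1) gives $\Phi_N(0)\to0$.

At $u=1$, all faces in the middle horizontal strip are plus. A vertical minus crossing therefore contains a $(-)$-path of diameter at least $N$. The field is now $-h_0$, so (K1) and spin-flip symmetry give $\Phi_N(1)\to1$. This contradicts (\ref{eq:decr}). Hence $h_c(T)\le\xi^{-5/2+\varepsilon}$.

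$2^\circ)$ \emph{Lower bound.} Let $h_0=\xi^{-5/2-\varepsilon}$, and suppose that $h_0>h_c(T)$. Now let $\Phi_N(u)$ be the average of $\PP_{h(u),u}(f_{a,b}=1)$ over $a,b\in\{N+1,\dots,2N\}$. By Propositions \ref{prop:h} and \ref{prop:slow}, the derivative in $u$ of each term is at least
\[
\bigl(\xi^{-21/8-o(1)}-2h_0\,\xi^{-1/8+o(1)}\bigr)V(r)-\xi^{-5/2}W_{a,b}\ge-\xi^{-5/2}W_{a,b}.
\]
Lemma \ref{lem:boundary} then gives $\Phi_N'(u)\ge-C\xi^{-1/2}$, so that
\begin{equation}\label{eq:incr}
\Phi_N(1)\ge\Phi_N(0)-\tfrac12.
\end{equation}

At $u=0$, the crossing fails only if there is a $(-*)$-path of diameter at least $N$. Since $h_0>h_c(T)$, (K1) gives $\Phi_N(0)\to1$. At $u=1$, a crossing is a $(+*)$-crossing in the field $-h_0$, so by symmetry $\Phi_N(1)\to0$. This contradicts (\ref{eq:incr}). Hence $h_c(T)\ge\xi^{-5/2-\varepsilon}$.

Since $\varepsilon$ is arbitrary, the theorem is proved. \qed

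\subsection{Proof of Corollary \ref{cor:density}}

The number $2p_c(T)-1$ is the mean spin at $h=h_c(T)$. By Theorem \ref{th:main}, it suffices to show that the mean spin is $h\,\xi^{7/4+o(1)}$ for $0<h\le\xi^{-9/4}$.

By (K2) and (K3), it is at most
\[ \frac hT\sum_y\langle\sigma_0\sigma_y\rangle_T\le ChR^{7/4}. \]

For the lower bound, let $M$ be the sum of the spins in $S(r)$. By Griffiths' inequalities, removing the field outside $S(r)$ lowers the mean spin, and $\langle\sigma_0M^k\rangle_T\ge0$ for every $k$. Since $hr^2\to0$, the mean spin is at least
\[
\frac{\langle\sigma_0e^{hM/T}\rangle_T}{\langle e^{hM/T}\rangle_T}\ge\frac h{2T}\sum_{y\in S(r)}\langle\sigma_0\sigma_y\rangle_T.
\]
For $y\in S(r)$, the event $G_0\cap G_y$ connects $0$ to $y$. Indeed, either the two circuits meet, or one lies inside the other and is crossed by the path leading to the outer one. By the FKG inequality and (\ref{eq:G}), $\langle\sigma_0\sigma_y\rangle_T\ge cr^{-1/4}$. So the mean spin is at least $chr^{7/4}$.

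Finally, $5/2-7/4=3/4$. \qed

\end{document}
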